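\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Area}{Area}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\defn}[1]{{\boldmath\bfseries#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Area and Euler characteristic of stable hypersurfaces]{Area and Euler characteristic of stable minimal hypersurfaces of hyperbolic five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact, two-sided, stable minimal hypersurface of a hyperbolic five-manifold has positive Euler characteristic $\chi$, and that its area lies between $2\pi^2\chi/7$ and $7\pi^2\chi/3$.
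This is a four-dimensional counterpart of the classical area--genus inequalities for stable minimal surfaces.
It requires no bound on the second fundamental form.
A similar comparison holds in every Einstein five-manifold of negative scalar curvature, up to the conformally invariant integral of the squared Weyl tensor over the hypersurface.
We deduce topological obstructions to stability and a compactness theorem under a bound on $\chi$ alone.
We also prove sharp Gauss--Bonnet--Chern inequalities for all compact minimal hypersurfaces of five-dimensional spaceforms, and a sharp inequality for the renormalized area.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Minimal surfaces are effective tools in hyperbolic three-manifolds largely because topology controls their area.
If $\Sigma$ is a compact, two-sided, stable minimal surface in such a manifold, then
\begin{equation}
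 \label{eqn:surface}
 -\pi\chi(\Sigma) \leq \Area(\Sigma) \leq -2\pi\chi(\Sigma) .
\end{equation}
The upper bound follows from the Gauss equation and the Gauss--Bonnet formula.
The lower bound, attributed to Uhlenbeck (see~\cite{Hass}), uses the second variation in the manner of Schoen and Yau~\cite{SchoenYau}.
Alexakis and Mazzeo~\cite{AM} extended the upper bound to the renormalized area of Graham and Witten~\cite{GW}.

There are Gauss--Bonnet--Chern formulas for the area and the renormalized area in higher dimensions.
They are due to Tyrrell~\cite{Tyrrell} and to Case, Graham, Kuo, Tyrrell, and Waldron~\cite{CGKTW} in dimension four, and to Case, Khaitan, Lin, Tyrrell, and Yuan~\cite[Corollaries~1.4 and~1.5]{CKLTY} in all even dimensions.
Their integrands have no sign, so they do not compare area with topology.
For instance, a compact minimal hypersurface of a hyperbolic five-manifold, with second fundamental form $L$, satisfies
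\begin{equation}
 \label{eqn:gbc-intro}
 4\pi^2\chi(\Sigma) = 3\Area(\Sigma) + \int_\Sigma \Bigl( \frac{1}{2}\lv L\rv^2 + 3\det L \Bigr) .
\end{equation}
As a function of $L$, this integrand is unbounded above and below.

We show that stability nevertheless forces the analogue of Inequality~\eqref{eqn:surface} in this dimension.
Throughout, hypersurfaces are connected, immersed, and without boundary, and stable hypersurfaces are two-sided by definition.

\begin{theorem}
 \label{thm:main}
 Let $j \colon \Sigma^4 \to (M^5,g)$ be a compact stable minimal hypersurface of a hyperbolic manifold.
 Then $\chi(\Sigma)>0$ and
 \begin{equation}
  \label{eqn:main}
  \frac{2\pi^2}{7}\chi(\Sigma) \leq \Area(\Sigma) \leq \frac{7\pi^2}{3}\chi(\Sigma) .
 \end{equation}
 Moreover, $\int_\Sigma \lv L\rv^4 \leq 112\pi^2\chi(\Sigma)$.
\end{theorem}

For comparison, a totally geodesic hypersurface has area $\frac{4\pi^2}{3}\chi(\Sigma)$.
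Theorem~\ref{thm:main} involves no assumption on the size of $L$, on the injectivity radius, or on the homotopy class of $j$.
We know of no earlier bound for the area by the Euler characteristic that holds for all compact stable minimal hypersurfaces of hyperbolic manifolds of some dimension greater than three.

Stable hypersurfaces are plentiful.
If $M^5$ is compact and oriented, then every nonzero class in $H_4(M;\mathbb{Z})$ contains a mass minimizer, which is a sum of smooth stable hypersurfaces with multiplicities.
Compact hyperbolic five-manifolds with such classes exist~\cite{Millson}.
Theorem~\ref{thm:main} determines the least mass, up to a universal factor, from the Euler characteristic of any minimizer.

The theorem is also a topological obstruction.
No mapping torus, no circle bundle, no connected sum of copies of $S^1\times S^3$, and no $S^2$-bundle over an orientable surface of positive genus admits a stable minimal immersion into a hyperbolic five-manifold.

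The comparison does not depend on the curvature being constant.
Denote by $\frac12 g\wedge g$ the curvature tensor with sectional curvature one.

\begin{theorem}
 \label{thm:general}
 There is an absolute constant $C$ with the following property.
 Let $j \colon \Sigma^4 \to (M^5,g)$ be a compact stable minimal hypersurface of a Riemannian manifold, and set $E := \Rm + \frac12 g\wedge g$.
 Then
 \begin{equation}
  \label{eqn:general}
  \frac{\pi^2}{4}\chi(\Sigma) - C\int_\Sigma \lv E\rv^2 \leq \Area(\Sigma) \leq 3\pi^2\chi(\Sigma) + C\int_\Sigma \lv E\rv^2 .
 \end{equation}
 In particular, there is an absolute constant $\varepsilon>0$ such that if the sectional curvatures of $g$ lie in $[-1-\varepsilon,-1+\varepsilon]$, then $\frac{\pi^2}{5}\chi(\Sigma) \leq \Area(\Sigma) \leq 4\pi^2\chi(\Sigma)$.
\end{theorem}

No derivative of the curvature of $g$ appears in Inequality~\eqref{eqn:general}.
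If $\Ric=-4g$, then $E$ is the Weyl tensor, and so the error is the integral of a conformal submanifold scalar of weight $-4$ in the sense of~\cite{CKLTY}.

Chodosh, Li, Minter, and Stryker~\cite{CLMS} proved a pointwise curvature estimate for stable hypersurfaces of five-manifolds.
Together with Theorem~\ref{thm:main}, it shows that the single integer $\chi(\Sigma)$ controls much more than the area.

\begin{corollary}
 \label{cor:topology}
 \leavevmode
 \begin{enumerate}
  \item There is an absolute constant $C$ such that if $\Sigma$ is as in Theorem~\ref{thm:main}, then its minimal volume, its simplicial volume, and its $L^2$-Betti numbers are all at most $C\chi(\Sigma)$.
  \item Fix a compact hyperbolic five-manifold $M$ and an integer $K$.
  Modulo reparameterization, the set of compact stable minimal hypersurfaces of $M$ with $\chi\leq K$ is sequentially compact in the smooth topology.
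  In particular, it contains finitely many diffeomorphism types.
 \end{enumerate}
\end{corollary}

The second statement resembles the compactness theorem of Choi and Schoen~\cite{ChoiSchoen} for surfaces of bounded genus.
Compactness theorems in higher dimensions, such as that of Sharp~\cite{Sharp}, usually assume an area bound.
Inequality~\eqref{eqn:main} also holds for complete hypersurfaces of finite area and finite topological type; see Proposition~\ref{prop:finite-area}.

The positivity in Theorem~\ref{thm:main} is a borderline case of a sharp inequality that holds without stability.
Given a minimal hypersurface, set
\begin{equation}
 \label{eqn:mu}
 \mu := \sup\left\{ \int_\Sigma \bigl( \lv L\rv^2f^2 - \lv\nabla f\rv^2 \bigr) : f\in C_c^\infty(\Sigma),\ \int_\Sigma f^2=1 \right\} .
\end{equation}
If $\Sigma$ is two-sided and $g$ has constant sectional curvature $\lambda$, then $-\mu-4\lambda$ is the bottom of the spectrum of the Jacobi operator.
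In a hyperbolic manifold, stability therefore means that $\mu\leq4$.

\begin{theorem}
 \label{thm:sharp}
 Let $j \colon \Sigma^4 \to (M^5,g)$ be a compact minimal hypersurface of a manifold with constant sectional curvature $\lambda$.
 Then
 \begin{equation}
  \label{eqn:sharp}
  3\lambda^2 - \frac{3}{16}\mu^2 \leq \frac{4\pi^2\chi(\Sigma)}{\Area(\Sigma)} \leq 3\lambda^2 - 2\lambda\mu + \frac{9}{16}\mu^2 .
 \end{equation}
 Equality holds on the left (resp.\ right) if and only if either $j$ is totally geodesic, or $\lambda>0$ and $j$ is locally congruent to the minimal Clifford hypersurface $S^1\times S^3$ (resp.\ $S^2\times S^2$).
\end{theorem}

When $\lambda=1$, Simons~\cite{Simons} proved that $\mu\geq4$ unless $j$ is totally geodesic, and $\mu=4$ characterizes the Clifford hypersurfaces (see~\cite{Perdomo}).
Theorem~\ref{thm:sharp} bounds $\mu$ from below in terms of area and topology.
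Case and Tyrrell~\cite{CaseTyrrell} earlier studied hypersurfaces of five-manifolds by combining the Gauss--Bonnet--Chern formula with pointwise inequalities for trace-free matrices.

Our last result concerns the renormalized area $\mathscr{A}$.
Its setting is that of the rigidity theorem~\cite[Theorem~1.6]{CKLTY}.

\begin{theorem}
 \label{thm:renormalized}
 Let $j \colon \Sigma^4 \to (M^5,g_+)$ be a conformally compact minimal hypersurface, with umbilic conformal infinity, of a conformally compact hyperbolic manifold.
 Then
 \begin{equation}
  \label{eqn:renormalized}
  \mathscr{A} \leq \frac{4\pi^2}{3}\chi(\Sigma) + \frac{\mu}{16}\int_\Sigma \lv L\rv^2 ,
 \end{equation}
 with equality if and only if $j$ is totally geodesic.
\end{theorem}

Here $\mu$ can be negative.
If $\mu\leq0$, then $\mathscr{A}\leq\frac{4\pi^2}{3}\chi(\Sigma)$, which is the four-dimensional form of the Alexakis--Mazzeo inequality.

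Our proofs build on the method of Schoen, Simon, and Yau~\cite{SSY}, who combined stability with the Simons identity and a refined Kato inequality.
In a hyperbolic five-manifold, the test functions $\lv L\rv$ and $1$ give $\int\lv L\rv^4\leq20\int\lv L\rv^2\leq80\Area(\Sigma)$.
When these estimates are inserted into Equation~\eqref{eqn:gbc-intro}, the area term cancels exactly.
This gives the sign of $\chi(\Sigma)$, but no area bound.
We obtain the area bound by merging the two test functions into $(\lv L\rv^2+12/7)^{1/2}$ and integrating the Simons identity against the weight $\lv L\rv^2/(\lv L\rv^2+4)$.

We do not claim that the constants in Inequality~\eqref{eqn:main} are optimal.
The method also stops at dimension four.
The Pfaffian of a $k$-dimensional hypersurface has degree $k$ in $L$, whereas the estimates of~\cite{SSY} control $\int\lv L\rv^p$ only for $p<4+\sqrt{8/k}$.

The remaining sections are arranged as follows.

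Section~\ref{sec:bg} fixes notation and records the pointwise facts that we need.

Section~\ref{sec:estimates} contains the integral estimates for $L$.

Section~\ref{sec:spaceforms} derives Theorems~\ref{thm:main} and~\ref{thm:sharp} from these estimates.

Section~\ref{sec:general} treats variable curvature and proves Theorem~\ref{thm:general}.

Section~\ref{sec:topology} proves Corollary~\ref{cor:topology} and treats hypersurfaces of finite area.

Section~\ref{sec:renormalized} proves Theorem~\ref{thm:renormalized}.

\section{Background}
\label{sec:bg}

The facts in this section are classical when the target has constant curvature.
We give proofs because we need the exact constants and the form of the errors in variable curvature.

\subsection{Minimal hypersurfaces}

Let $j\colon\Sigma^4\to(M^5,g)$ be a minimal hypersurface.
We write $h:=j^\ast g$ and denote by $\nabla$ its Levi-Civita connection.
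Integrals are taken over $\Sigma$ with respect to the Riemannian measure of $h$.
Greek letters are abstract indices on $\Sigma$, and $\Delta:=-\nabla^\alpha\nabla_\alpha$.

The second fundamental form $L$ with respect to a local unit normal $\nu$ is symmetric and trace-free.
We denote its eigenvalues by $\kappa_1,\dotsc,\kappa_4$, and abbreviate
\begin{equation*}
 S := \lv L\rv^2, \qquad A := \Area(\Sigma) .
\end{equation*}
Expressions that are even in $L$ are globally defined.
We call $j$ \defn{stable} if it has a global unit normal and
\begin{equation}
 \label{eqn:stable}
 \int \bigl( S+\Ric(\nu,\nu) \bigr)f^2 \leq \int\lv\nabla f\rv^2
\end{equation}
for all $f\in C_c^\infty(\Sigma)$.
A \defn{hyperbolic manifold} is a complete manifold with constant sectional curvature $-1$.

Fix $\lambda\in\mathbb{R}$ and set $E:=\Rm-\frac{\lambda}{2}g\wedge g$.
The letter $C$ denotes an absolute constant that may change from line to line, and $O(\varphi)$ denotes a tensor of norm at most $C\varphi$.
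The Gauss and Codazzi equations give
\begin{align}
 \label{eqn:gauss} \Rm^h &= \frac{\lambda}{2}h\wedge h + \frac12 L\wedge L + j^\ast E , \\
 \label{eqn:codazzi} \nabla_\alpha L_{\beta\gamma}-\nabla_\beta L_{\alpha\gamma} &= O(\lv E\rv) .
\end{align}
Since $L$ is trace-free, Equation~\eqref{eqn:codazzi} also gives $\nabla^\beta L_{\beta\gamma}=O(\lv E\rv)$.

\subsection{The Pfaffian}

The \defn{Pfaffian} $\Pf$ of $h$ is a quadratic polynomial in $\Rm^h$.
We normalize it so that the Gauss--Bonnet--Chern formula for compact $\Sigma$ reads
\begin{equation}
 \label{eqn:gbc}
 \int\Pf = 4\pi^2\chi(\Sigma) .
\end{equation}
Suppose that a curvature operator is diagonal, with eigenvalues $K_{ik}$, in the basis $e_i\wedge e_k$ determined by an orthonormal frame.
Then its Pfaffian is $K_{12}K_{34}+K_{13}K_{24}+K_{14}K_{23}$.

\begin{lemma}
 \label{lem:pfaffian}
 On a minimal hypersurface of a five-manifold,
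 \begin{gather}
  \label{eqn:pfaffian} \Pf = 3\lambda^2-\frac{\lambda}{2}S+3\det L + O\bigl(\lv E\rv(\lv\lambda\rv+S+\lv E\rv)\bigr) , \\
  \label{eqn:det} -\frac{1}{16}S^2 \leq 3\det L \leq \frac{3}{16}S^2 .
 \end{gather}
 Equality holds on the left of~\eqref{eqn:det} exactly when the eigenvalues have the form $(3\kappa,-\kappa,-\kappa,-\kappa)$, and on the right exactly when they have the form $(\kappa,\kappa,-\kappa,-\kappa)$, up to order.
\end{lemma}

\begin{proof}
 The tensor $\Rm^h-j^\ast E$ is diagonal in a principal frame, with $K_{ik}=\lambda+\kappa_i\kappa_k$.
 Since $\sum_{i<k}\kappa_i\kappa_k=-S/2$, Equation~\eqref{eqn:pfaffian} follows.

 As their sum vanishes, the eigenvalues of $L$ can be written as
 \begin{equation*}
  x+y+z,\quad x-y-z,\quad -x+y-z,\quad -x-y+z .
 \end{equation*}
 Set $q:=x^2+y^2+z^2$.
 Then $S=4q$ and $\det L=2(x^4+y^4+z^4)-q^2$.
 Moreover, $q^2/3\leq x^4+y^4+z^4\leq q^2$.
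 Equality holds on the left exactly when $x^2=y^2=z^2$, and on the right exactly when two of $x,y,z$ vanish.
\end{proof}

\subsection{The Kato inequality and the Simons identity}

The refined Kato inequality goes back to Schoen, Simon, and Yau~\cite{SSY}.

\begin{lemma}
 \label{lem:kato}
 On a minimal hypersurface of a five-manifold,
 \begin{equation*}
  \frac38\lv\nabla S\rv^2 \leq S\bigl( \lv\nabla L\rv^2 + C\lv E\rv\lv\nabla L\rv \bigr) .
 \end{equation*}
\end{lemma}

\begin{proof}
 Let $T$ be a totally symmetric, trace-free three-tensor on $\mathbb{R}^4$.
 Fix an orthonormal basis, and let $a,b$ range over $\{2,3,4\}$.
 Then
 \begin{align*}
  \lv T(e_1,\cdot,\cdot)\rv^2 &= T_{111}^2+2\sum_a T_{11a}^2+\sum_{a,b}T_{1ab}^2 , \\
  \lv T\rv^2 &\geq T_{111}^2+3\sum_a T_{11a}^2+3\sum_{a,b}T_{1ab}^2 .
 \end{align*}
 Also $T_{111}^2=(\sum_aT_{1aa})^2\leq3\sum_{a,b}T_{1ab}^2$.
 Hence $\lv T(e,\cdot,\cdot)\rv^2\leq\frac23\lv T\rv^2$ for every unit vector $e$.

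 Consider now the three-tensors that are symmetric and trace-free in their last two indices.
 On this space, the kernel of skew-symmetrization in the first two indices consists of the totally symmetric, trace-free tensors.
 Let $T$ be the orthogonal projection of $\nabla L$ onto this kernel, and set $T':=\nabla L-T$.
 Equation~\eqref{eqn:codazzi} gives $T'=O(\lv E\rv)$.
 Since $\nabla_eS=2\langle L,\nabla_eL\rangle$, we obtain
 \begin{equation*}
  \lv\nabla S\rv \leq 2\lv L\rv\bigl( \sqrt{2/3}\,\lv T\rv+\lv T'\rv \bigr) .
 \end{equation*}
 Square this and use $\lv T\rv,\lv T'\rv\leq\lv\nabla L\rv$.
\end{proof}

We write the identity of Simons~\cite{Simons} in a divergence form that does not involve derivatives of $E$.

\begin{lemma}
 \label{lem:simons}
 On a minimal hypersurface of a five-manifold, the one-form
 \begin{equation*}
  V_\alpha := L^{\beta\gamma}\nabla_\beta L_{\alpha\gamma}-L_\alpha{}^\gamma\nabla^\beta L_{\beta\gamma}
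 \end{equation*}
 satisfies
 \begin{align*}
  V &= \frac12\nabla S+O(\lv L\rv\lv E\rv) , \\
  \nabla^\alpha V_\alpha &= \lv\nabla L\rv^2-S(S-4\lambda)+O\bigl(\lv E\rv S+\lv E\rv^2\bigr) .
 \end{align*}
\end{lemma}

\begin{proof}
 The first formula follows from Equation~\eqref{eqn:codazzi}.
 For the second, differentiate to obtain
 \begin{equation*}
  \nabla^\alpha V_\alpha = (\nabla^\alpha L^{\beta\gamma})(\nabla_\beta L_{\alpha\gamma}) - \lv\nabla^\beta L_{\beta\gamma}\rv^2 + L^{\beta\gamma}(\nabla^\alpha\nabla_\beta-\nabla_\beta\nabla^\alpha)L_{\alpha\gamma} .
 \end{equation*}
 The first term equals $\lv\nabla L\rv^2-\frac12\lv\nabla_\alpha L_{\beta\gamma}-\nabla_\beta L_{\alpha\gamma}\rv^2$.
 The first two terms therefore add up to $\lv\nabla L\rv^2+O(\lv E\rv^2)$.

 By the Ricci identity, the last term equals $\sum_{i<k}K^h_{ik}(\kappa_i-\kappa_k)^2$, where $K^h_{ik}$ are the sectional curvatures of $h$ in a principal frame.
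 Equation~\eqref{eqn:gauss} gives $K^h_{ik}=\lambda+\kappa_i\kappa_k+O(\lv E\rv)$.
 Finally, minimality gives
 \begin{equation*}
  \sum_{i<k}(\kappa_i-\kappa_k)^2=4S , \qquad \sum_{i<k}\kappa_i\kappa_k(\kappa_i-\kappa_k)^2=-S^2 . \qedhere
 \end{equation*}
\end{proof}

When $g$ has constant sectional curvature $\lambda$, Lemmas~\ref{lem:kato} and~\ref{lem:simons} become
\begin{align}
 \label{eqn:kato} \frac38\lv\nabla S\rv^2 &\leq S\lv\nabla L\rv^2 , \\
 \label{eqn:simons} \frac12\Delta S &= S(S-4\lambda)-\lv\nabla L\rv^2 .
\end{align}

\section{Integral curvature estimates}
\label{sec:estimates}

Here $j\colon\Sigma^4\to(M^5,g)$ is a compact minimal hypersurface and $g$ has constant sectional curvature $\lambda$.
By the definition~\eqref{eqn:mu} of $\mu$, every $f\in C^\infty(\Sigma)$ satisfies
\begin{equation}
 \label{eqn:spectral}
 \int(S-\mu)f^2\leq\int\lv\nabla f\rv^2 .
\end{equation}
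We begin with the Schoen--Simon--Yau estimate, keeping its exact constants.

\begin{proposition}
 \label{prop:ssy}
 We have
 \begin{gather}
  \label{eqn:L2} \int S\leq\mu A , \\
  \label{eqn:L4} 4\lambda\int S \leq \int S^2\leq(3\mu-8\lambda)\int S .
 \end{gather}
\end{proposition}

\begin{proof}
 Taking $f=1$ in Inequality~\eqref{eqn:spectral} gives Inequality~\eqref{eqn:L2}.
 Integrating Equation~\eqref{eqn:simons} gives
 \begin{equation}
  \label{eqn:integrated-simons}
  \int\lv\nabla L\rv^2=\int S(S-4\lambda) ,
 \end{equation}
 and hence the left side of~\eqref{eqn:L4}.

 Let $\delta>0$ and $f:=(S+\delta)^{1/2}$.
 Inequality~\eqref{eqn:kato} implies that $\lv\nabla f\rv^2\leq\frac23\lv\nabla L\rv^2$.
 Insert $f$ into Inequality~\eqref{eqn:spectral} and let $\delta\to0$.
 The result is $\int(S-\mu)S\leq\frac23\int S(S-4\lambda)$, which is the right side of~\eqref{eqn:L4}.
\end{proof}

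The next estimate is the one that produces the area bound.

\begin{proposition}
 \label{prop:weighted}
 If $\lambda=-1$, then $f:=(S+12/7)^{1/2}$ satisfies
 \begin{equation}
  \label{eqn:weighted}
  \int\lv\nabla f\rv^2\leq\frac23\int S^2 .
 \end{equation}
 If in addition $\mu\leq4$, then
 \begin{equation}
  \label{eqn:key}
  \int S^2\leq\frac{48}{7}\int S+\frac{144}{7}A \leq 48A .
 \end{equation}
\end{proposition}

\begin{proof}
 Set $w:=S/(S+4)$, so that $\nabla w=4(S+4)^{-2}\nabla S$.
 Multiply Equation~\eqref{eqn:simons} by $w$, integrate by parts, and apply Inequality~\eqref{eqn:kato}.
 This gives
 \begin{equation}
  \label{eqn:weighted-simons}
  \int S^2 = \int\left( \frac{S\lv\nabla L\rv^2}{S+4}+\frac{2\lv\nabla S\rv^2}{(S+4)^2} \right) \geq \int\frac{3S+28}{8(S+4)^2}\lv\nabla S\rv^2 .
 \end{equation}
 Observe that
 \begin{equation*}
  (3S+28)\Bigl(S+\frac{12}{7}\Bigr)-3(S+4)^2=\frac{64}{7}S\geq0 .
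 \end{equation*}
 Consequently
 \begin{equation}
  \label{eqn:pointwise}
  \frac{3S+28}{8(S+4)^2}\lv\nabla S\rv^2 \geq \frac{3\lv\nabla S\rv^2}{8(S+12/7)}=\frac32\lv\nabla f\rv^2 .
 \end{equation}
 This proves Inequality~\eqref{eqn:weighted}.

 If $\mu\leq4$, then Inequalities~\eqref{eqn:spectral} and~\eqref{eqn:weighted} give
 \begin{equation*}
  \int\Bigl( S^2-\frac{16}{7}S-\frac{48}{7} \Bigr)=\int(S-4)f^2\leq\frac23\int S^2 .
 \end{equation*}
 This is the first inequality in~\eqref{eqn:key}.
 The second follows from $\int S\leq4A$.
\end{proof}

\section{Gauss--Bonnet--Chern inequalities in spaceforms}
\label{sec:spaceforms}

We keep the assumptions of Section~\ref{sec:estimates}.
Equation~\eqref{eqn:gbc} and Lemma~\ref{lem:pfaffian} give
\begin{equation}
 \label{eqn:two-sided}
 -\frac{1}{16}\int S^2 \leq 4\pi^2\chi(\Sigma)-3\lambda^2A+\frac{\lambda}{2}\int S \leq \frac{3}{16}\int S^2 .
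\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
 Here $\lambda=-1$ and $\mu\leq4$.
 The left side of~\eqref{eqn:two-sided} and the first inequality in~\eqref{eqn:key} give
 \begin{equation}
  \label{eqn:lower}
  4\pi^2\chi(\Sigma)\geq3A+\frac12\int S-\frac{1}{16}\int S^2\geq\frac{12}{7}A+\frac{1}{14}\int S .
 \end{equation}
 Hence $\chi(\Sigma)>0$ and $A\leq\frac{7\pi^2}{3}\chi(\Sigma)$.
 The right side of~\eqref{eqn:two-sided} and Inequalities~\eqref{eqn:L2} and~\eqref{eqn:key} give
 \begin{equation}
  \label{eqn:upper}
  4\pi^2\chi(\Sigma)\leq3A+\frac12\int S+\frac{3}{16}\int S^2\leq14A .
 \end{equation}
 Finally, $\int S^2\leq48A\leq112\pi^2\chi(\Sigma)$.
\end{proof}

\begin{remark}
 The conclusion $\chi(\Sigma)>0$ tolerates a definite amount of instability.
 Suppose only that $\lambda=-1$ and $\mu\leq11/2$.
 Then $\int S\leq\frac{11}{2}A$, and Inequality~\eqref{eqn:weighted} gives $\int S^2\leq\frac{159}{14}\int S+\frac{198}{7}A$.
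 It follows that $4\pi^2\chi(\Sigma)\geq\frac{5}{64}A$.
 Thus every compact, two-sided minimal hypersurface of a hyperbolic five-manifold with $\chi\leq0$ has a Jacobi eigenvalue less than $-3/2$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
 If $j$ is totally geodesic, then $\mu=0$, and equality holds throughout~\eqref{eqn:sharp} by~\eqref{eqn:two-sided}.
 Suppose instead that $\int S>0$.
 Proposition~\ref{prop:ssy} shows that $\mu>0$ and $\mu\geq4\lambda$.
 In particular, $\frac{9}{16}\mu-2\lambda>0$.
 Inserting the right side of~\eqref{eqn:L4} into~\eqref{eqn:two-sided} yields
 \begin{equation*}
  -\frac{3\mu}{16}\int S\leq4\pi^2\chi(\Sigma)-3\lambda^2A\leq\Bigl(\frac{9\mu}{16}-2\lambda\Bigr)\int S .
 \end{equation*}
 Inequality~\eqref{eqn:sharp} now follows from Inequality~\eqref{eqn:L2}.

 Suppose that equality holds on either side of~\eqref{eqn:sharp}.
 Then $\int S=\mu A$, so a constant function attains the supremum~\eqref{eqn:mu}.
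 Its Euler--Lagrange equation gives $S\equiv\mu$.
 Equality also holds on the right side of~\eqref{eqn:L4}, and so $\mu=4\lambda$.
 Hence $\lambda>0$, and Equation~\eqref{eqn:integrated-simons} gives $\nabla L=0$.

 A minimal hypersurface of a five-manifold of curvature $\lambda>0$ with $S\equiv4\lambda$ is locally one of the Clifford hypersurfaces $S^1\times S^3$ and $S^2\times S^2$~\cite{CDK,Lawson}.
 By Lemma~\ref{lem:pfaffian}, only the former gives equality on the left of~\eqref{eqn:det}, and only the latter gives equality on the right.
 Conversely, both have $S\equiv\mu=4\lambda$, so every step in the corresponding estimate is an equality.
\end{proof}

\section{Targets of variable curvature}
\label{sec:general}

The weight $w$ in Proposition~\ref{prop:weighted} is bounded, and the test function $f$ grows linearly in $\lv L\rv$.
For this reason all errors caused by variable curvature can be estimated by the $L^2$-norm of $E$.

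\begin{proof}[Proof of Theorem~\ref{thm:general}]
 Take $\lambda=-1$ in Section~\ref{sec:bg}.
 Set
 \begin{equation*}
  e:=\lVert E\rVert_{L^2(\Sigma)},\qquad b:=\lVert1+S\rVert_{L^2(\Sigma)},\qquad \mathcal{E}:=e(b+e) .
 \end{equation*}
 Integrating the formula for $\nabla^\alpha V_\alpha$ in Lemma~\ref{lem:simons} gives $\lVert\nabla L\rVert_{L^2}\leq C(b+e)$.
 The Cauchy--Schwarz inequality then gives
 \begin{equation}
  \label{eqn:errors}
  \int\lv E\rv\bigl(1+S+\lv\nabla L\rv+\lv E\rv\bigr)\leq C\mathcal{E} .
 \end{equation}

 Let $w$ and $f$ be as in Proposition~\ref{prop:weighted} and its proof.
 We have $0\leq w\leq1$ and
 \begin{equation*}
  \lv L\rv\lv\nabla w\rv\leq\frac{8S}{(S+4)^2}\lv\nabla L\rv\leq\frac12\lv\nabla L\rv .
 \end{equation*}
 Lemma~\ref{lem:simons} therefore yields
 \begin{equation*}
  \nabla^\alpha(wV_\alpha)=\frac{S\lv\nabla L\rv^2}{S+4}+\frac{2\lv\nabla S\rv^2}{(S+4)^2}-S^2+O\bigl(\lv E\rv(S+\lv\nabla L\rv+\lv E\rv)\bigr) .
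 \end{equation*}
 By Lemma~\ref{lem:kato} and Inequality~\eqref{eqn:pointwise}, the sum of the first two terms on the right is at least $\frac32\lv\nabla f\rv^2-C\lv E\rv\lv\nabla L\rv$.
 Integrating and using Inequality~\eqref{eqn:errors}, we find that
 \begin{equation*}
  \int\lv\nabla f\rv^2\leq\frac23\int S^2+C\mathcal{E} .
 \end{equation*}
 Since $\Ric(\nu,\nu)=-4+O(\lv E\rv)$, applying Inequality~\eqref{eqn:stable} to $1$ and to $f$ gives
 \begin{equation}
  \label{eqn:general-key}
  \int S\leq4A+C\mathcal{E},\qquad \int S^2\leq\frac{48}{7}\int S+\frac{144}{7}A+C\mathcal{E} .
 \end{equation}
 In particular, $b^2\leq57A+Ce(b+e)$.
 Hence $b\leq C(\sqrt{A}+e)$, and so
 \begin{equation}
  \label{eqn:absorb}
  \mathcal{E}\leq Ce\bigl(\sqrt{A}+e\bigr) .
 \end{equation}

 By Lemma~\ref{lem:pfaffian} and Inequality~\eqref{eqn:errors}, both sides of~\eqref{eqn:two-sided} hold up to an error $C\mathcal{E}$.
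 Using~\eqref{eqn:general-key} in the computations~\eqref{eqn:lower} and~\eqref{eqn:upper} gives
 \begin{equation*}
  \frac{12}{7}A-C\mathcal{E}\leq4\pi^2\chi(\Sigma)\leq14A+C\mathcal{E} .
 \end{equation*}
 Inequality~\eqref{eqn:absorb} and Young's inequality turn this into
 \begin{equation*}
  \frac43A-Ce^2\leq4\pi^2\chi(\Sigma)\leq16A+Ce^2 ,
 \end{equation*}
 which is Inequality~\eqref{eqn:general}.

 An algebraic curvature tensor is determined by its sectional curvatures.
 The pinching hypothesis thus gives $\lv E\rv\leq C\varepsilon$, and hence $e^2\leq C\varepsilon^2A$.
 The final assertion follows by taking $\varepsilon$ small.
\end{proof}

\section{Topological applications}
\label{sec:topology}

We use the following consequence of the stable Bernstein theorem in $\mathbb{R}^5$, due to Chodosh, Li, Minter, and Stryker~\cite{CLMS}.
Let $D$ be a compact, two-sided, stable minimal hypersurface-with-boundary immersed in a complete five-manifold with sectional curvatures in $[-1,1]$.
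Then $\lv L\rv(x)\min\{1,d_D(x,\partial D)\}\leq C$ for all $x\in D$.

\begin{lemma}
 \label{lem:bounded-geometry}
 Let $\Sigma$ be a complete stable minimal hypersurface of a hyperbolic five-manifold $M$.
 For each $\ell\geq0$, the norm $\lv\nabla^\ell L\rv$ is bounded by a constant depending only on $\ell$.
 The injectivity radius of the universal cover of $\Sigma$ is bounded below by a positive absolute constant.
 If $M$ is compact, then the injectivity radius of $\Sigma$ is bounded below by a positive constant depending only on $M$.
\end{lemma}

\begin{proof}
 The estimate just quoted gives $\lv L\rv\leq C$.
 The universal cover of $\Sigma$ is immersed in $\mathbb{H}^5$.
 Near each point it is therefore a minimal graph, with a uniform $C^2$-bound, over a ball of uniform size.
 Interior elliptic estimates bound the derivatives of $L$.

 The sectional curvatures of $\Sigma$ are bounded by Equation~\eqref{eqn:gauss}, so it remains to exclude short geodesic loops.
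 A geodesic of $\Sigma$ has geodesic curvature at most $C$ in the target.
 Such a curve cannot return to its starting point within a uniform length in $\mathbb{H}^5$.
 If $M$ is compact, then the same is true in $M$, with a length depending on its injectivity radius.
\end{proof}

We also use results of Cheeger and Gromov~\cite{CG1,CG2}.
Let $X$ be a complete manifold of finite volume whose universal cover has bounded sectional curvature and positive injectivity radius.
Then the $L^2$-Betti numbers of $X$ are at most a constant times its volume, where the constant depends only on these bounds and the dimension.
If $X$ is also diffeomorphic to the interior of a compact manifold-with-boundary, then the Gauss--Bonnet--Chern formula holds on $X$.

\begin{proof}[Proof of Corollary~\ref{cor:topology}]
 By Lemma~\ref{lem:bounded-geometry}, a fixed multiple of $h$ has sectional curvatures in $[-1,1]$.
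 Hence the minimal volume of $\Sigma$ is at most $CA$.
 The simplicial volume is at most a dimensional constant times the minimal volume~\cite{Gromov}, and the $L^2$-Betti numbers are at most $CA$ by the Cheeger--Gromov bound.
 The first statement now follows from Theorem~\ref{thm:main}.

 Let $j_i\colon\Sigma_i\to M$ be a sequence as in the second statement.
 Theorem~\ref{thm:main} bounds the areas.
 Lemma~\ref{lem:bounded-geometry} bounds the curvature tensors and all of their derivatives from above, and the injectivity radii from below.
 Since each $\Sigma_i$ is connected, the diameters are bounded as well.

 By Cheeger--Gromov compactness, after passing to a subsequence there are a compact manifold $\Sigma$ and diffeomorphisms $\phi_i\colon\Sigma\to\Sigma_i$ for which $(j_i\circ\phi_i)^\ast g$ converges smoothly to a metric.
 The bounds on $\nabla^\ell L$ control all derivatives of $j_i\circ\phi_i$ and of their unit normals.
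 A further subsequence thus converges smoothly to a two-sided minimal immersion.
 Inequality~\eqref{eqn:stable} passes to the limit.
\end{proof}

The same tools extend the area bounds to noncompact hypersurfaces.

\begin{proposition}
 \label{prop:finite-area}
 Let $\Sigma$ be a complete stable minimal hypersurface of finite area in a hyperbolic five-manifold.
 If $\Sigma$ is diffeomorphic to the interior of a compact manifold-with-boundary, then the conclusions of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
 Lemma~\ref{lem:bounded-geometry} and the Cheeger--Gromov theorem show that Equation~\eqref{eqn:gbc} holds.
 By completeness, there are $\eta_i\in C_c^\infty(\Sigma;[0,1])$ such that $\eta_i\to1$ pointwise and $\sup\lv\nabla\eta_i\rv\to0$.
 The area is finite, and $L$ and its derivatives are bounded.
 We may therefore multiply Equation~\eqref{eqn:simons} by $\eta_iw$, integrate, and let $i\to\infty$ to obtain~\eqref{eqn:weighted-simons}.
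 For the same reason, Inequality~\eqref{eqn:stable} for $\eta_i$ and $\eta_if$ passes to the limit.
 These are the only inputs to Inequalities~\eqref{eqn:key}, \eqref{eqn:lower}, and~\eqref{eqn:upper} that required compactness.
\end{proof}

\section{A rigidity result for the renormalized area}
\label{sec:renormalized}

We use the definitions of conformally compact submanifolds and renormalized integrals from~\cite{CKLTY}.
Let $j$ be as in Theorem~\ref{thm:renormalized}, and let $\varrho$ be a defining function for the boundary of $\Sigma$.
Two facts are needed.
First, the renormalized integral of $\Pf$ equals $4\pi^2\chi(\Sigma)$; this is due to Albin~\cite{Albin} (see~\cite[Equation~(1.1)]{CKLTY}).
Second, $\lv L\rv$ is at most a constant multiple of $\varrho^4$, because the conformal infinity is umbilic~\cite[Lemma~8.1]{CKLTY}.

In particular, $S$ is bounded, is integrable, and tends to zero at infinity.
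Thus $\mu$ is finite, and Equation~\eqref{eqn:pfaffian} gives
\begin{equation}
 \label{eqn:renormalized-gbc}
 4\pi^2\chi(\Sigma)=3\mathscr{A}+\int\Bigl(\frac12S+3\det L\Bigr) .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:renormalized}]
 Let $\eta_i$ be cutoff functions as in the proof of Proposition~\ref{prop:finite-area}.
 Equation~\eqref{eqn:simons} gives
 \begin{equation*}
  \int\eta_i^2\lv\nabla L\rv^2=\int\eta_i^2S(S+4)-\int\eta_i\langle\nabla\eta_i,\nabla S\rangle .
 \end{equation*}
 The last integral has absolute value at most $2\sup\lv\nabla\eta_i\rv\,\lVert L\rVert_{L^2}\lVert\eta_i\nabla L\rVert_{L^2}$.
 It follows that $\nabla L\in L^2$ and $\int\lv\nabla L\rv^2=\int S(S+4)$.

 The function $u:=\lv L\rv$ is locally Lipschitz, and Inequality~\eqref{eqn:kato} gives $\lv\nabla u\rv^2\leq\frac23\lv\nabla L\rv^2$ almost everywhere.
 Hence $u\in W^{1,2}(\Sigma)$.
 Since $\Sigma$ is complete, $C_c^\infty(\Sigma)$ is dense in this space.
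 Therefore
 \begin{equation}
  \label{eqn:chain}
  \int(S-\mu)u^2\leq\int\lv\nabla u\rv^2\leq\frac23\int\lv\nabla L\rv^2=\frac23\int S(S+4) .
 \end{equation}
 Rearranging gives
 \begin{equation}
  \label{eqn:noncompact-L4}
  \int S^2\leq(3\mu+8)\int S .
 \end{equation}
 Equation~\eqref{eqn:renormalized-gbc} and Inequality~\eqref{eqn:det} now yield
 \begin{equation*}
  4\pi^2\chi(\Sigma)-3\mathscr{A}\geq\frac12\int S-\frac{1}{16}\int S^2\geq-\frac{3\mu}{16}\int S .
 \end{equation*}
 This is Inequality~\eqref{eqn:renormalized}, and it is an equality if $L=0$.

 Suppose that equality holds and that $L$ does not vanish identically.
 Then both inequalities in~\eqref{eqn:chain} are equalities.
 On the open set $\{u>0\}$, where $u$ is smooth, this gives
 \begin{equation*}
  \Delta u=(S-\mu)u \qquad\text{and}\qquad \lv\nabla L\rv^2=\frac32\lv\nabla u\rv^2 .
 \end{equation*}
 Since $u$ tends to zero at infinity, it attains a positive maximum.
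 At such a point $\nabla u=0$, and hence $\nabla L=0$.
 Evaluating Equation~\eqref{eqn:simons} there gives
 \begin{equation*}
  (S-\mu)S=u\Delta u=\frac12\Delta S=S(S+4) .
 \end{equation*}
 Thus $\mu=-4$.
 This contradicts Inequality~\eqref{eqn:noncompact-L4}, which forces $3\mu+8>0$.
\end{proof}

\end{document}
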